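\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\HH{{\mathbb H}}
\def\F{{\mathcal F}}
\def\LL{{\mathcal L}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\Tr{\operatorname{Tr}}
\def\Lip{\operatorname{Lip}}
\def\Sine{{\mathrm{Sine}_\beta}}
\def\e{\epsilon}
\def\z{\zeta}

\begin{document}

\title[Bulk universality of Gelfand-Tsetlin patterns]{A necessary and sufficient condition for bulk universality of Gelfand-Tsetlin patterns at every $\beta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $\beta$-corners process is a random Gelfand-Tsetlin pattern with a prescribed top row. For $\beta=1,2,4$ it describes the eigenvalues of the minors of an invariant random matrix with fixed spectrum, and for $\beta=2$ it is the uniform pattern.

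We attach an explicit number $N$ to each top row, level and point of the real line. For every $\beta>0$ we prove that the particles on that level near that point converge, after rescaling, to the $\Sine$ process if and only if $N\to\infty$. No assumption is made on the top row or the level. The rate of convergence is a power of $N$, and neighbouring levels converge jointly to the $\beta$ bead process. The proof combines a local law, valid for all top rows, with a coupling of two patterns.
\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be a Hermitian matrix with eigenvalues $x\in\R^n$, let $U$ be a Haar distributed unitary matrix, and let $\lambda^{(r)}$ be the spectrum of the top left $r\times r$ corner of $UBU^*$. By Baryshnikov, \cite{Bar}, $(\lambda^{(1)},\ldots,\lambda^{(n)})$ is a uniformly random Gelfand-Tsetlin pattern with top row $x$. Metcalfe, \cite{Met}, studied level $q$ of this pattern when the entries of $x$ stay bounded, their empirical measure converges, and $q/n\to\alpha\in(0,1)$. He proved that the correlation kernel near a fixed point of the bulk converges to the Sine kernel.

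The uniform pattern is the case $\beta=2$ of the $\beta$-corners process. Real symmetric matrices give $\beta=1$. For $\beta\ne2$ the determinantal formula behind \cite{Met} is unavailable. Our main result, stated precisely in Section \ref{secR}, covers all $\beta$ and identifies the exact range of universality:

\begin{thm}
Let $\beta>0$, and consider any sequence of top rows, levels $q$ and points $c\in\R$. The particles on level $q$ can be rescaled around $c$ so as to converge to the $\Sine$ process if and only if the number $N$ of equation \eqref{eqN} tends to infinity.
\end{thm}

In the setting of \cite{Met}, $N$ is of order $n$. The theorem also applies when $q$ or $n-q$ grows arbitrarily slowly, and when $c$ approaches an edge. To our knowledge, bulk universality for general top rows was not known for any $\beta\neq2$, and the necessary and sufficient condition is new also for $\beta=2$.

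Sufficient conditions for Sine kernel limits have been found in several related determinantal models. See Petrov, \cite{Pet}, and Gorin, \cite{Gor}, for discrete patterns, Gorin and Petrov, \cite{GP}, for non-colliding walks, Claeys, Neuschel and Venker, \cite{CNV}, for Gaussian perturbations, and Himwich, \cite{Him}, for rising GUE minors. Che and Landon, \cite{CL}, treat sums of invariant matrices for $\beta=1,2$. For general $\beta$, Najnudel and Vir\'ag, \cite{NV}, found the bulk limit when the top row is a Hermite $\beta$-ensemble. Other regimes of the $\beta$-corners process include levels of fixed size (Cuenca, \cite{Cue}), the global scale (Gorin and Huang, \cite{GH}, Galligo and Najnudel, \cite{GN}) and the edge (Huang, Xu and Xu, \cite{HXX}). We do not use the recent characterisations of $\Sine$ in \cite{BH} and \cite{Ass}.

Several ideas in the proof come from work on Dyson Brownian motion. Local laws are proved along characteristics in \cite{HL}, \cite{vSW}. Fixed energy universality is obtained in \cite{BEYY}, \cite{LSY} by driving two systems with the same noise and averaging out a random shift. Bao and Xu, \cite{BX}, use a coupling with common weights at the edge of the Hermite corners process. The function $f$ in Lemma \ref{lemCon} is Bourgade's observable, \cite{Bou}, and the quantity $Q$ there is modelled on the two-resolvent traces of Cipolloni, Erd\H{o}s and Henheik, \cite{CEH}.

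Sections \ref{secM} and \ref{secG} define the model and its deterministic approximation, Section \ref{secR} states the results, and Section \ref{secEx} gives examples. The local law is proved in Section \ref{secL}, sufficiency in Section \ref{secS}, and necessity in Section \ref{secNec}.

\subsection{The $\beta$-corners process}\label{secM}

Fix $\beta>0$, and let $\HH$ be the open upper half plane. Let $\gamma_1,\gamma_2,\ldots$ be independent Gamma variables with shape $\beta/2$ and mean $1$. Given a row $x\in\R^k$, define
\begin{equation}\label{eqsW}
s(z):=\sum_i\frac1{x_i-z},\qquad F:=-\frac1s,\qquad W(z):=\sum_i\frac{\gamma_i}{x_i-z}.
\end{equation}
The next row, $x^+$, consists of the $k-1$ zeros of the polynomial $W(z)\prod_i(x_i-z)$. Equivalently, it is the spectrum of the compression of $\operatorname{diag}(x)$ to the orthogonal complement of the vector $(\sqrt{\gamma_i})_i$. When the $x_i$ are distinct, $x^+$ has the Dixon-Anderson density, proportional to $\prod_{i<j}|x_i^+-x_j^+|\prod_{i,j}|x_i^+-x_j|^{\beta/2-1}$ on rows interlacing with $x$ (see \cite{For}, Chapter 4).

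Starting from a top row $x\in\R^n$, and using fresh weights at each step, we obtain the $\beta$-corners process $x(t)=\lambda^{(n-t)}$, $0\le t<n$. We write $s_t,F_t$ for the functions \eqref{eqsW} of $x(t)$. For a measure or point process $\Xi$, we write $\Xi(\varphi):=\int\varphi\,d\Xi$. We use two known facts.

\begin{enumerate}
\item[(A)] The Hermite $\beta$-ensemble of size $k$ has density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_ie^{-\beta\lambda_i^2/4}$. The step above maps it to the ensemble of size $k-1$, \cite{GS}. The empirical measure of $\lambda/\sqrt k$ tends in probability to the semicircle law on $[-2,2]$, \cite{AGZ}. For $\psi\in(0,\pi)$, the points $\pi^{-1}\sqrt k\sin\psi\,(\lambda_i-2\sqrt k\cos\psi)$ converge to $\Sine$, a stationary process of intensity $1$, \cite{VV}. With the same scaling, finitely many consecutive levels converge jointly, \cite{NV}. We call the limit the $\beta$ bead process with angle $\psi$.
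\item[(B)] For non-zero $\varphi\in C_c^\infty(\R)$, $\Sine(\varphi(\cdot/L))-L\int\varphi$ converges in law to a non-degenerate Gaussian as $L\to\infty$, \cite{Leb}.
\end{enumerate}

\subsection{The deterministic approximation}\label{secG}

For $u\in\HH$ and $0\le t<n$, the equation
\begin{equation}\label{eqSub}
\z=F_0(u+t\z)
\end{equation}
has a unique solution $\z=\F_t(u)$ in $\HH$. The function $S_t:=-1/\F_t$ is the Stieltjes transform of a measure $\mu_t$ of mass $n-t$. Up to normalisation, $\mu_t$ is the free compression of the empirical measure of $x$ (see \cite{BB} and \cite{NS}, Lecture 14). Uniqueness gives
\begin{equation}\label{eqSemi}
\F_m(u)=\F_t\big(u+(m-t)\F_m(u)\big),\qquad 0\le t\le m<n.
\end{equation}

Now fix a level $q\in\{1,\ldots,n-1\}$ and $c\in\R$, and put $m:=n-q$. Consider the equation
\begin{equation}\label{eqw}
\sum_{i=1}^n\frac w{c+w-x_i}=m,\qquad w\in\HH.
\end{equation}
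It says that $w$ is a fixed point of $w\mapsto mF_0(c+w)$. This map of $\HH$ to itself is not the identity, so by the Schwarz lemma there is at most one root, and it is simple. If there is no root, set $N:=0$. Otherwise set
\begin{equation}\label{eqN}
\rho:=\frac{m\Im w}{\pi|w|^2},\qquad N:=(\Im w)^2\,\bigg|\frac m{w^2}-\sum_{i=1}^n\frac1{(c+w-x_i)^2}\bigg|.
\end{equation}
Then $\rho$ is the density of $\mu_m$ at $c$, and
\begin{equation}\label{eqN2}
N=\Im(w)\Im(-m/w)\,|1-mF_0'(c+w)|\le2m.
\end{equation}

\subsection{Statement of the main results}\label{secR}

Point processes converge in distribution for the vague topology.

\begin{thm}\label{thMain}
Fix $\beta>0$. For each $n$ choose a top row in $\R^n$, a level $q_n\in\{1,\ldots,n-1\}$, $c_n\in\R$ and $\hat\rho_n>0$. Let $w_n,\rho_n,N_n$ be given by \eqref{eqw} and \eqref{eqN}. The following are equivalent:
\begin{enumerate}
\item[(i)] the points $\hat\rho_n(\lambda_i^{(q_n)}-c_n)$ converge to $\Sine$;
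\item[(ii)] $N_n\to\infty$ and $\hat\rho_n/\rho_n\to1$.
\end{enumerate}
When these hold, all correlation measures converge vaguely. If also $\arg w_n\to\psi\in(0,\pi)$, then for each fixed $J$ the levels $q_n,\ldots,q_n+J$, rescaled in the same way, converge jointly to the $\beta$ bead process with angle $\psi$.
\end{thm}

Sufficiency comes with a bound that is uniform in all the data:

\begin{thm}\label{thRate}
There exist $C,\delta>0$, depending only on $\beta$, with the following property. Take any $x,q,c$ with $N>0$, and let $\Xi$ be the process of the points $\rho(\lambda_i^{(q)}-c)$. Then for all Lipschitz $\varphi:\R\to\R$ supported in $[-N^\delta,N^\delta]$,
$$
\big|\E e^{i\Xi(\varphi)}-\E e^{i\Sine(\varphi)}\big|\le C(1+\Lip\varphi)N^{-\delta}.
$$
\end{thm}

Both directions of Theorem \ref{thMain} rest on a local law without hypotheses. The error has the form obtained for $\beta$-ensembles in \cite{BMP}.

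\begin{thm}\label{thLL}
For each $p\ge2$ there is a constant $C$, depending only on $\beta$ and $p$, such that for all $n$, $x\in\R^n$, $0\le m<n$ and $u\in\HH$,
$$
\|s_m(u)-S_m(u)\|_p\le C/\Im u.
$$
\end{thm}

\begin{rem}
The exponent $\delta$ is small and has not been optimised. Our convergence is that of point processes and correlation measures. The pointwise convergence of the $\beta=2$ kernel in \cite{Met} is not extended here.
\end{rem}

\subsection{Examples}\label{secEx}

\subsubsection{A convergent top row}\label{secEx1}
Suppose that the empirical measure of $x$ converges weakly to a probability measure $\mu$, not necessarily of compact support. Let $q_n/n\to\alpha\in(0,1)$ and $c_n\to c$, and suppose that $\int w(c+w-\xi)^{-1}\mu(d\xi)=1-\alpha$ has a root in $\HH$. This is the condition $c\in A_\alpha$ of \cite{Met}. The root is simple, again by the Schwarz lemma, and $w_n$ converges to it by Hurwitz's theorem. Hence $N_n/n$ has a positive limit, and Theorem \ref{thMain} applies for every $\beta$.

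\subsubsection{Levels near the top or the bottom}
Let $x=(-k,\ldots,k)$, $c=0$ and $m=o(k)$. If $m\to\infty$ then $s_0(mz)\to i\pi$ locally uniformly in $\HH$, and so $N\sim m$. Since $N\le 2m$ in all cases, the limit is $\Sine$ exactly when $m\to\infty$.

Next let the entries of $x$ be uniformly bounded, with empirical mean $0$ and variance $1$. Let $q=o(n)$ and $c=2\sqrt{q/n}\cos\psi$, with $\psi\in(0,\pi)$ fixed. For $w=\omega\sqrt{n/q}$, equation \eqref{eqw} reads $1-2\omega^{-1}\cos\psi+\omega^{-2}=o(1)$. Thus $N\sim2q\sin^3\psi$, and the limit is $\Sine$ exactly when $q\to\infty$.

\subsubsection{A top row with two values}
Let $k$ entries equal $1$ and the others $0$, as in Collins, \cite{Col}, and let $c\in(0,1)$. Equation \eqref{eqw} is now quadratic. With $\Delta:=4qc(n-k)-(nc+q-k)^2$, we find that $N=0$ when $\Delta\le0$, and otherwise
$$
\rho=\frac{\sqrt\Delta}{2\pi c(1-c)},\qquad N=\frac{\Delta^{3/2}}{4c(1-c)\sqrt{k(n-k)qm}}.
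$$
Suppose that $k,n-k,q,m$ are all of order $n$. At distance $\varepsilon$ inside a zero of $\Delta$ that stays away from $0$ and $1$, the condition is $n\varepsilon^{3/2}\to\infty$. Near the hard edge $0$, which occurs when $k=q$, it is $n\sqrt c\to\infty$.

\section{The local law}\label{secL}

Constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$, and the thresholds meant by `large' and `small', depend only on $\beta$ and on the exponent $p\ge2$ in use. In statements about one step, expectations are over the weights of that step, and a superscript $+$ refers to the next row.

If $f:\HH\to\HH$ is holomorphic and $|z'-z|\le\frac34\Im z$, the Schwarz-Pick lemma gives
\begin{equation}\label{eqSP}
\begin{gathered}
|f'(z)|\le\frac{\Im f(z)}{\Im z},\qquad |f(z')-f(z)|\lesssim\frac{\Im f(z)}{\Im z}|z'-z|,\\
\Im f(z')\asymp\Im f(z),\qquad|f(z')|\asymp|f(z)|.
\end{gathered}
\end{equation}

\begin{lem}\label{lemFix}
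Let $\phi:\HH\to\HH$ be holomorphic with $\phi(\z_0)=\z_0$. Put $y:=\Im\z_0$, and assume that $D:=1-\phi'(\z_0)\ne0$. Then
\begin{equation}\label{eqFix}
\z-\phi(\z)=D(\z-\z_0)\big(1+O(|\z-\z_0|/y)\big),\qquad|\z-\z_0|\le\tfrac34y.
\end{equation}
Let $\Psi$ be holomorphic on the disc $|\z-\z_0|\le y/2$, with $\e:=\sup|\Psi|/(y|D|)$ small. Then $\phi+\Psi$ has a fixed point $\z_1$ such that
$$
\z_1-\z_0=D^{-1}\Psi(\z_0)(1+O(\e)),\qquad1-(\phi+\Psi)'(\z_1)=D(1+O(\e)).
$$
\end{lem}

\begin{proof}
Put $T(\z):=(\z-\z_0)/(\z-\bar\z_0)$. By the Schwarz lemma, $T\circ\phi=kT$ with $|k|\le1$ and $k(\z_0)=1-D$. Rearranging,
$$
\z-\phi(\z)=(\z-\z_0)(1-k(\z))\frac{\phi(\z)-\bar\z_0}{\z_0-\bar\z_0}.
$$
Applying \eqref{eqSP} to $i(1-k)$ and to $\phi$ gives \eqref{eqFix}. Rouch\'e's theorem then gives a fixed point with $|\z_1-\z_0|\lesssim\e y$. The remaining claims follow from \eqref{eqFix} and Cauchy's estimates, which give $\Psi'=O(\e|D|)$ and $\phi''=O(|D|/y)$ on $|\z-\z_0|\le y/4$.
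\end{proof}

Given a row and $z\in\HH$, put $\eta:=\Im z$, $b_i:=1/(x_i-z)$, and
$$
M:=\eta\Im s=\eta^2\sum|b_i|^2,\quad\tau:=\frac{\Im F}\eta=\frac{\sum|b_i|^2}{|s|^2},\quad\kappa:=\frac{F'}\tau,\quad d:=1-\Re\kappa.
$$
Note that $|\kappa|\le1$, $\tau M\le1$ and $|F|^2=\eta^2\tau/M$. We also use the standard bound
\begin{equation}\label{eqMZ}
\Big\|\sum(\gamma_i-1)a_i\Big\|_p\lesssim\Big(\sum|a_i|^2\Big)^{1/2}.
\end{equation}

\begin{lem}\label{lemBas}
\begin{enumerate}
\item[(a)] $\sum|b_i|^2|b_i-s'/s|^2=\tau d|s|^2/(2\eta^2)$.
\item[(b)] $|F''|\lesssim\tau\sqrt d/\eta$, and $d(z')\asymp d(z)$ whenever $|z'-z|\le\frac34\eta$.
\item[(c)] If $M$ is large, then $\|s/W-1\|_p\lesssim\sqrt\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The numbers $e_i:=b_i/\bar b_i=1+2i\eta b_i$ have modulus $1$. Let $\bar e$ denote their mean under weights proportional to $|b_i|^2$, which is $\eta s'/\Im s$. Then $|\bar e|=|\kappa|$ and $2i\eta s'/s=\bar e-\kappa$. Hence $2i\eta(b_i-s'/s)=(e_i-\bar e)-(1-\kappa)$. Its mean square is $1-|\kappa|^2+|1-\kappa|^2=2d$.

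(b) Let $\nu$ be the measure on $\R$ in the Nevanlinna representation of $F$. Then $\int|\xi-z|^{-2}\nu(d\xi)\le\tau$ and $\tau d=2\eta^2\int|\xi-z|^{-4}\nu(d\xi)$. The first claim follows by Cauchy-Schwarz, and the second from \eqref{eqSP}.

(c) We have $\eta\Im W=\sum\gamma_i\eta^2|b_i|^2$, where the coefficients are at most $1$ and sum to $M$. Thus $\E e^{-\lambda\eta\Im W}\le(1+2\lambda/\beta)^{-\beta M/2}$ for $\lambda\ge0$. The negative moments of $\eta\Im W$ are therefore at most those of a Gamma variable with shape $\beta M/2$ and mean $M$. So $\|\Im s/\Im W\|_{4p}\lesssim1$. By \eqref{eqMZ}, $\|W-s\|_{4p}\lesssim M^{-1/2}\Im s$, and hence $\|s/W\|_{2p}\lesssim1$. Finally, $\|(W-s)/s\|_{2p}\lesssim\sqrt\tau$.
\end{proof}

\begin{lem}\label{lemStep}
Suppose that $M=M(z)$ is large and $|\z|\lesssim|F(z)|$. Then
$$
F^+(z-\z)-F(z)=\frac{F'(z-\z)}{1-F'(z-\z)}\,(F(z)-\z)+\mathcal E\Im F(z),
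$$
where $|\mathcal E|\lesssim1/M$ surely, $\|\mathcal E\|_p\lesssim\sqrt{\tau d}/M$, and $|\E\mathcal E|\lesssim\tau\sqrt d/M$.
\end{lem}

\begin{proof}
Put $z':=z-\z$. Since $|\z|\lesssim\eta/M$, the values of $|s|,M,\tau,d$ at $z'$ are comparable to those at $z$. We have $s^+=s-W'/W$. Its value when all $\gamma_i=1$ is $\tilde s:=s-s'/s$, and $\tilde F:=-1/\tilde s=F/(1-F')$. Put $r:=F(z)-F(z')-\z F'(z')$. Then
$$
\tilde F(z')-F(z)=\frac{F'(z')(F(z)-\z)-r}{1-F'(z')}.
$$
Here $|F'(z')|\lesssim1/M$, and Lemma \ref{lemBas}(b) gives $|r|\lesssim\Im F(z)\,\tau\sqrt d/M$.

It remains to estimate $F^+-\tilde F$ at $z'$. Write
$$
\Omega:=s^+-\tilde s=-\frac\chi W,\qquad\chi:=\sum(\gamma_i-1)b_i(b_i-s'/s).
$$
Applying \eqref{eqSP} to $W$ and $s$ shows that $|\Omega|\lesssim1/\eta$, and $|s^+|\asymp|\tilde s|\asymp|s|$. By \eqref{eqMZ} and Lemma \ref{lemBas},
$$
\|\Omega\|_p\lesssim\frac{\sqrt{\tau d}}\eta,\qquad|\E\Omega|=\Big|\E\Big[\frac\chi s\Big(\frac sW-1\Big)\Big]\Big|\lesssim\frac{\tau\sqrt d}\eta.
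$$
Now use $F^+-\tilde F=\Omega/(\tilde ss^+)=\Omega/\tilde s^2+O(|\Omega|^2/|s|^3)$, together with $1/(\eta|s|^2)=\Im F/M$ and $\eta|s|\ge M$.
\end{proof}

Fix $u\in\HH$ and $m<n$. For $t\le m$ put $\ell:=m-t$, and let $\z_t\in\HH$ be the fixed point of
$$
\phi_t(\z):=F_t(u+\ell\z).
$$
This is \eqref{eqSub} with $x(t)$ as top row. In particular $\z_0=\F_m(u)$ and $\z_m=F_m(u)$. Put
$$
\eta:=\Im u,\quad y:=\Im\z_0,\quad K:=\eta\Im S_m(u),\quad\eta_t:=\eta+\ell y,\quad\omega_t:=\frac y{\eta_t}\Big(\frac\eta{\eta_t}\Big)^{1/4}.
$$
Comparison with an integral gives $\sum_{t<m}\omega_t\le4\min(1,my/\eta)$. Let $\sigma$ be the first time at which $|\z_t-\z_0|>y/2$, or $m$ if there is no such time. Let $d_t$ be the value of $d$ for the row $x(t)$ at the point $u+\ell\z_t$.

\begin{prop}\label{prMart}
If $K$ is large, then
$$
\Big\|\max_{t\le\sigma}|\z_t-\z_0|\Big\|_p\lesssim\frac yK\Big(\sum_{t<m}\omega_t\big\|d_t^{1/4}1_{t<\sigma}\big\|_p^2\Big)^{1/2}\lesssim\frac yK.
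$$
\end{prop}

\begin{proof}
Condition on the rows up to a time $t<\sigma$. At the point $z:=u+\ell\z_t$ we have $\tau\asymp y/\eta_t$ and $M\asymp K\eta_t/\eta$. Put $D:=1-\phi_t'(\z_t)=1-\ell\tau\kappa$. Since $\ell\tau=1-\eta/\Im z$,
\begin{equation}\label{eqD}
|D|\ge\Re D=(1-\ell\tau)+\ell\tau d_t\ge\max(\eta/\Im z,\ d_t/2).
\end{equation}
Therefore $M|D|\gtrsim K$ and
$$
\varepsilon_t:=\frac{\sqrt{d_t}}{M|D|}\lesssim\frac{d_t^{1/4}}{M|D|^{3/4}}\lesssim\frac{d_t^{1/4}}K\Big(\frac\eta{\eta_t}\Big)^{1/4}.
$$

For $|\z-\z_t|\le\frac34\Im\z_t$, apply Lemma \ref{lemStep} at the point $u+\ell\z$. Using \eqref{eqFix},
$$
\Psi(\z):=\phi_{t+1}(\z)-\phi_t(\z)=O(\tau|D|y)+O(y|\mathcal E|),
$$
and at $\z=\z_t$ we have exactly $\Psi(\z_t)=\mathcal E\Im\z_t$. Define $\e$ as in Lemma \ref{lemFix}. Then $\e\lesssim\tau+1/(M|D|)\lesssim1/K$ surely. Cauchy's formula on the circle of radius $\frac34\Im\z_t$ gives $\|\e\|_2\lesssim\tau+\sqrt\tau\varepsilon_t\lesssim\sqrt\tau$. Lemma \ref{lemFix} yields $\z_{t+1}-\z_t=D^{-1}\Psi(\z_t)(1+O(\e))$, and so
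$$
\|\z_{t+1}-\z_t\|_p\lesssim y\sqrt\tau\,\varepsilon_t,\qquad|\E(\z_{t+1}-\z_t)|\lesssim y\tau\varepsilon_t.
$$
Split the stopped process into a martingale and a predictable part. Burkholder's inequality bounds the first, and the triangle and Cauchy-Schwarz inequalities bound the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thLL}]
Put $Z(u):=\eta|s_m(u)-S_m(u)|$, and let $\mathcal G(u)$ be the event that $|\z_t-\z_0|\le y/2$ for all $t\le m$. For large $K$, Proposition \ref{prMart} gives $\P(\mathcal G(u)^c)\lesssim K^{-p}$. On $\mathcal G(u)$,
\begin{equation}\label{eqZ}
Z(u)=\eta\frac{|\z_m-\z_0|}{|\z_m\z_0|}\le\frac{2K}y|\z_m-\z_0|\le K.
\end{equation}

We claim that $\P(Z(u)>4k)\lesssim k^{-p}$ for all large $k\ge K$. This is trivial if $k\ge n-m$, since $Z\le2(n-m)$. Otherwise, by continuity, there is a point $u'$ vertically above or equal to $u$ with $\Im u'\Im S_m(u')=k$. For real $\xi$,
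$$
\eta\Big|\frac1{\xi-u}-\frac1{\xi-u'}\Big|\le\frac{(\Im u')^2}{|\xi-u'|^2}.
$$
Summing and integrating this, on $\mathcal G(u')$ we get
$$
Z(u)\le Z(u')+\Im u'\big(\Im s_m(u')+\Im S_m(u')\big)\le4k.
$$
This proves the claim, which holds for every $p$. It gives the theorem when $K$ is bounded. When $K$ is large it gives $\|Z1_{\mathcal G(u)^c}\|_p\lesssim1$, while \eqref{eqZ} and Proposition \ref{prMart} give $\|Z1_{\mathcal G(u)}\|_p\lesssim1$.
\end{proof}

\section{Proof of Theorem \ref{thRate}}\label{secS}

The model is covariant under affine maps, and $N$ is invariant. In this section we work at the point $0$ with density $1/\pi$. Given $g$ with $\Im g=1$, put
$$
\z:=-1/g,\qquad y:=\Im\z=|\z|^2\le1.
$$
No constant below depends on $g$. This matters because $y\to0$ near a soft edge.

\begin{definition}
The pair $(x,m)$ is $R$-flat with slope $g$ if $my\ge R$ and
$$
|S_t(z+(m-t)\z)-g|\le1/R
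$$
whenever $0\le(m-t)y\le R$, $|z|\le R$ and $z+(m-t)\z\in\HH$.
\end{definition}

\begin{lem}\label{lemFlat}
Suppose that $c=0$, $\rho=1/\pi$ and $N$ is large. Then $(x,m)$ is $R$-flat with slope $g=-m/w$, for some $R\asymp\sqrt N$.
\end{lem}

\begin{proof}
The map $\phi(\z'):=F_0(m\z')$ fixes $\z=w/m$. By \eqref{eqN2}, $N=my|D|\le2my$, where $D=1-\phi'(\z)$. The number $\F_t(z+(m-t)\z)$ is the fixed point of
$$
\z'\mapsto F_0\big(m\z'+z-(m-t)(\z'-\z)\big).
$$
For $|\z'-\z|\le y/2$, the argument of $F_0$ differs from $m\z'$ by at most $2R$. By \eqref{eqSP}, this map differs from $\phi$ by $O(R/m)$. Lemma \ref{lemFix} applies with $\e\lesssim R/N$. Hence the fixed point is $\z+O(yR/N)$, and $S_t(z+(m-t)\z)=g+O(R/N)$. Take $R$ to be a small multiple of $\sqrt N$.
\end{proof}

Let $L$ be large, and put $\delta_0:=\min(1/10,1/\beta)$ and $A:=L^{\delta_0/8}$.

\begin{prop}\label{prCoup}
Let $(x,m)$ and $(x',m')$ be $L^4$-flat with the same slope, and suppose that each top row has distinct entries. The two patterns can be coupled so that, with probability $1-O(L^{-\delta_0})$,
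$$
\Big|\sum_i\varphi\big(x_i(m-j)-j\Re\z\big)-\sum_i\varphi\big(x_i'(m'-j)-j\Re\z\big)\Big|\lesssim L^{-\delta_0/4}\Lip\varphi
$$
for all integers $0\le j\le A/y$ and all Lipschitz $\varphi$ supported in $[-A,A]$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thRate}]
We may assume that $N$ is large, $c=0$ and $\rho=1/\pi$. Since $w$, $N$ and the law of the pattern depend continuously on $x$, we may also assume distinct entries. By Lemma \ref{lemFlat}, $(x,m)$ is $L^4$-flat with $L\asymp N^{1/8}$. The slope is $g=i-\cot\psi$, where $\psi=\arg w$.

Keep these data fixed. Let $\lambda$ be a Hermite $\beta$-ensemble of size $2k$, and let $k\to\infty$. For the row $\lambda/\sqrt k$, the function $s_0/k$ converges in probability, locally uniformly, to the root $\mathsf s(z)\in\HH$ of $\mathsf s^2+z\mathsf s+2=0$. Take $m'=k$ and $c'=2\cos\psi$. The limit of equation \eqref{eqw} is $w\,\mathsf s(c'+w)=-1$, which has the root $e^{i\psi}$. As in Section \ref{secEx1}, $w'\to e^{i\psi}$, $\rho'/k\to\pi^{-1}\sin\psi$ and $N'\to\infty$, in probability. Put
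$$
x':=\sqrt k\sin\psi\,(\lambda-2\sqrt k\cos\psi).
$$
By Lemma \ref{lemFlat}, $(x',k)$ is $L^4$-flat with slope $g$ with probability tending to $1$. The $o(1)$ errors in the scale and the slope are harmless here, since $L$ and $g$ are fixed.

Apply Proposition \ref{prCoup} conditionally on $x'$, with $j=0$. By (A), the row $x'(k)/\pi$ converges to $\Sine$. Letting $k\to\infty$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thMain}, except for (i)$\Rightarrow$(ii)]
Theorem \ref{thRate} shows that (ii) implies (i). Normalise as above. The number of particles in $[-T,T]$ is at most $2T\Im s_m(iT)$. This is bounded in every $L^p$ by Theorem \ref{thLL} and Lemma \ref{lemFlat}, and so the correlation measures converge. Finally suppose that $\arg w_n\to\psi\in(0,\pi)$. For each fixed $L$, the data are eventually $L^4$-flat with slope $i-\cot\psi$. Repeat the last proof with $j=0,\ldots,J$, using the multilevel statement in (A), and let $L\to\infty$.
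\end{proof}

\subsection{The coupling}\label{secCoup}

Consider an $L^4$-flat pair $(x,m)$. Define
$$
z_t:=iA+(m-t)\z,\qquad\eta_t:=\Im z_t,\qquad\tau_t:=y/\eta_t,
$$
so that $z_{t+1}=z_t-\z$ and $\eta_{t+1}=(1-\tau_t)\eta_t$. Let $\mathcal D_t$ be the disc $|z-z_t|\le\eta_t/4$. Let $t_1$ and $t_2$ be the first times at which $\eta_t\le L^2$ and $\eta_t\le L$ respectively, and put $z_*:=z_{t_2}$. The \emph{phase} of the row at time $t$ is
$$
\Theta_t:=\sum_i\arg(x_i(t)-z_t),\qquad\arg\in(-\pi,0).
$$
Call the time $t$ \emph{regular} if $|s_t-g|\le\eta_t^{-3/4}$ on $\mathcal D_t$. Call the row $x(t_2)$ \emph{typical} if
\begin{gather}
\big|\pi\#\{i:x_i(t_2)<E\}+\Theta_{t_2}-\Im(g(E-z_*))\big|\le L^{1/100}\ \text{ for }|E-\Re z_*|\le L^3,\label{eqT1}\\
\Im s_{t_2}(\Re z_*+iL^3)\le2,\qquad|s_{t_2}(z_*)-g|\le L^{-99/100}.\label{eqT2}
\end{gather}
We need three lemmas, which are proved in Section \ref{secC}.

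\begin{lem}\label{lemGood}
With probability $1-O(1/L)$, every time in $[t_1,m]$ is regular and $x(t_2)$ is typical.
\end{lem}

\begin{lem}\label{lemPhase}
The distribution function of $\Theta_{t_2}$ modulo $\pi$ differs from the uniform one by $O(L^{-\delta_0})$.
\end{lem}

The third lemma concerns a smooth family of rows $x^\nu$ with distinct entries, at a time $t\in[t_2,m]$. All rows in the family are advanced with the same weights. Put $v:=\partial_\nu x^\nu$ and $f(z):=\sum v_i/(x_i^\nu-z)$, so that $\partial_\nu s=-f'$. Define
$$
\vartheta:=\Im f(z_t),\qquad a:=\eta_tf'(z_t),\qquad Q:=\eta_t^3\sum_i\frac{v_i^2}{|x_i^\nu-z_t|^4}.
$$

\begin{lem}\label{lemCon}
\begin{enumerate}
\item[(a)] If $\Im s(z_t)\le2$, then $\eta_t^2|f''|\lesssim\sqrt Q$ and $\eta_t|f'|\lesssim|a|+\sqrt Q$ on $\mathcal D_t$.
\item[(b)] There is a constant $C_1\ge1$ such that $\LL:=\vartheta^2+\eta_t^{-1/4}(Q+C_1|a|^2)$ satisfies
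$$
\E\LL^+\le\big(1+O(\tau_t\eta_t^{-1/4})\big)\LL
$$
whenever $t<m$ and $|s-g|\le\eta_t^{-1/2}$ on $\mathcal D_t$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Proposition \ref{prCoup}]
Shift time in the second pattern so that $m'=m$. By Lemma \ref{lemPhase} and the quantile coupling, we can couple the patterns up to time $t_2$ so that their phases agree modulo $\pi$ up to $O(L^{-\delta_0})$. By Lemma \ref{lemGood} we may assume that both rows at time $t_2$ are typical. From now on $x$ and $x'$ denote these two rows, in increasing order.

\emph{Aligning the rows.} Add entries $-\infty$, with argument $-\pi$, to one of the rows so that the phases agree up to $O(L^{-\delta_0})$ as real numbers. Then add entries $+\infty$, with argument $0$, to one of the rows so that the lengths agree. This preserves \eqref{eqT1} and \eqref{eqT2}. Put $\theta_i:=\arg(x_i-z_*)$, and define $\theta_i'$ likewise.

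By \eqref{eqT1}, both counting functions are within $O(L^{1/100})$ of the same line of slope $1/\pi$ for $|E-\Re z_*|\le L^3$. So if $x_i$ or $x_i'$ is within $L^3/2$ of $\Re z_*$, then $|x_i-x_i'|\lesssim L^{1/100}$, and hence $|\theta_i-\theta_i'|\lesssim L^{1/100}/|x_i-z_*|$. Otherwise $x_i$ and $x_i'$ lie on the same side of $\Re z_*$, and $|\theta_i-\theta_i'|\lesssim L/|x_i-\Re z_*|+L/|x_i'-\Re z_*|$. Summing with \eqref{eqT2},
\begin{equation}\label{eqInit}
\sum(\theta_i-\theta_i')^2\lesssim L^{1/50}\cdot L^{-1}+L^2\cdot L^{-3}\lesssim L^{-1+1/50}.
\end{equation}

\emph{Interpolation.} For $0<\nu<1$ define $x^\nu$ by $\arg(x_i^\nu-z_*)=(1-\nu)\theta_i+\nu\theta_i'$. Its entries are finite and distinct. Advance all these rows with the same weights. As $\nu\to0$, the zeros of $W$ between the poles that stay bounded converge, and the other zeros escape to infinity, their number on each side being unchanged. By induction on $t$, the finite limits of the entries of $x^\nu(t)$ form a $\beta$-corners process started from $x$. The limit $\nu\to1$ gives one started from $x'$. This is our coupling.

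At time $t_2$ we have $\vartheta=\sum(\theta_i'-\theta_i)=O(L^{-\delta_0})$ and $Q=\eta_{t_2}\sum(\theta_i-\theta_i')^2\lesssim L^{1/50}$. Moreover
$$
\eta_{t_2}s^\nu(z_*)=\frac1{2i}\sum_j\big(e^{-2i((1-\nu)\theta_j+\nu\theta_j')}-1\big)
$$
has derivative $-a$ in $\nu$, and its second derivative is $O(1)$ by \eqref{eqInit}. Comparing its values at $\nu=0,1$ through \eqref{eqT2} gives $|a|\lesssim L^{1/100}$. Thus $\bar\LL_t:=\int_0^1\LL_t^\nu\,d\nu$ satisfies
$$
\bar\LL_{t_2}\lesssim L^{-2\delta_0}+L^{-1/4+1/50}\lesssim L^{-2\delta_0}.
$$

\emph{Contraction.} Suppose that $t$ is regular for the first pattern and that $\bar\LL_t\le L^{-\delta_0}$. Then $\int(|a|+\sqrt Q)\,d\nu\lesssim\eta_t^{1/8}$. Integrating $\partial_\nu s=-f'$ at $z_t$ shows that $\Im s^\nu(z_t)\le2$ for all $\nu$. Lemma \ref{lemCon}(a) then gives $|s^\nu-s^0|\lesssim\eta_t^{-7/8}$ on $\mathcal D_t$. So Lemma \ref{lemCon}(b) applies to every $\nu$.

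Let $\sigma\le m$ be the first time at which one of the two suppositions fails, or $m$ if there is none. Since $\sum_t\tau_t\eta_t^{-1/4}\lesssim1$, we obtain $\E\bar\LL_\sigma\lesssim L^{-2\delta_0}$. By Markov's inequality and Lemma \ref{lemGood}, both suppositions hold for all $t\in[t_2,m]$ with probability $1-O(L^{-\delta_0})$.

On this event take $t=m-j$, so that $\eta_t\asymp A$ and $\Re z_t=j\Re\z$. Since $\Im s^\nu(z_t)\le2$, only $O(A)$ entries of $x^\nu(t)$ are within $A$ of $\Re z_t$. By Cauchy-Schwarz, their values of $|v_i|$ sum to $O(A\sqrt Q)$. Integrating over $\nu$ bounds the difference in the proposition by $O(A^{9/8}L^{-\delta_0/2}\Lip\varphi)$, which suffices.
\end{proof}

\subsection{Calculations}\label{secC}

\begin{proof}[Proof of Lemma \ref{lemGood}]
Fix $t'\in[t_1,m]$, put $\eta:=\eta_{t'}$, and take $u$ with $|u-z_{t'}|\le\eta/2$. Apply Proposition \ref{prMart} at $u$ with final time $t'$. Flatness gives $K\asymp\eta$ and $\z_0=\z+O(yL^{-4})$. So, outside an event of probability $O(\eta^{-p/8})$, we have $|\z_t-\z|\lesssim y\eta^{-7/8}$ for all $t\le t'$.

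Let $t\le t'$ satisfy $\eta_t\le2\eta$. Then $s_t=-1/\z_t=g+O(\eta^{-7/8})$ at the point $u+(t'-t)\z_t$, which is within $O(\eta^{1/8})$ of $u+(t'-t)\z$. By \eqref{eqSP}, the same estimate holds on the unit disc around $u+(t'-t)\z$. As $u$ runs over a net of $O(\eta^2)$ points, these discs cover $\mathcal D_t$. Moreover $O(\log L)$ choices of $t'$ account for all $t\in[t_1,m]$. Since $\eta\ge A$, a union bound with $p$ large proves the first claim.

Now let $s:=s_{t_2}$. Theorem \ref{thLL} and flatness give $\|s(z)-g\|_p\lesssim1/\Im z$ for $z\in\HH$ with $|z-z_*|\le2L^3$. Markov's inequality gives \eqref{eqT2}. For \eqref{eqT1}, put $\Theta(z):=\sum\arg(x_i(t_2)-z)$, so that $d\Theta=-\Im(s\,dz)$. Integrate from $z_*$ vertically to height $L^3$, then horizontally, then down to $E+i$. This gives
$$
\big\|\Theta(E+i)-\Theta_{t_2}+\Im(g(E+i-z_*))\big\|_p\lesssim\log L.
$$
Take $b_j$ at the point $E+i$. Since $|b_j|\le1$,
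$$
\Theta(E+i0)-\Theta(E+i)=\sum_j\arg(1+ib_j)=\Re s(E+i)+O(\Im s(E+i)).
$$
This differs from $\Re g$ by $O(1)$ in $L^p$. As $\Theta(E+i0)=-\pi\#\{x_j<E\}$, the left side of \eqref{eqT1} has $L^p$ norm $O(\log L)$. Take a union bound over a grid of spacing at most $1$, and use the monotonicity of the counting function.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemPhase}]
Let $t\in[t_1,t_2)$ be regular, and write $\eta,\tau$ for $\eta_t,\tau_t$. Evaluate $s$ and $W$ at $z_{t+1}$. Cauchy's estimate gives $s'=O(\eta^{-7/4})$ between $z_t$ and $z_{t+1}$. Since $\prod(x_j^+-z)$ is a real multiple of $W(z)\prod(x_i-z)$, we have, modulo $\pi$,
$$
\Theta_{t+1}-\Theta_t\equiv\Im(\z s)+\arg W+O(y\eta^{-7/4}).
$$
Now $\z s=-s/g$, and $\Im(\log(s/g)-s/g)=O(|s/g-1|^2)=O(y\eta^{-3/2})$. With $X:=W/s-1$, it follows that
$$
\Theta_{t+1}-\Theta_t-\arg g\equiv\arg(1+X)+O(\tau\eta^{-1/2}).
$$
Here $\E X=0$, $\E|X|^3\lesssim\tau^{3/2}\le\tau\eta^{-1/2}$, and
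$$
\E X^2=\frac{2s'}{\beta s^2}=O(\tau\eta^{-3/4}),\qquad\E|X|^2=\frac{2\tau}\beta\big(1+O(\eta^{-3/4})\big).
$$
For integers $k\ge1$ and all $X\ne-1$,
$$
e^{2ik\arg(1+X)}=1+2ik\Im(X-X^2/2)-2k^2(\Im X)^2+O(k^3|X|^3).
$$
Therefore, for $k\le L^{1/10}$,
$$
\E e^{2ik(\Theta_{t+1}-\Theta_t-\arg g)}=e^{-2k^2\tau/\beta}+O(k^3\tau\eta^{-1/2}).
$$

Let $\sigma$ be the first time from $t_1$ on that is not regular, and put $Y_t:=|\E[e^{2ik\Theta_t}1_{\sigma\ge t}]|$. Then
$$
Y_{t+1}\le e^{-2k^2\tau_t/\beta}Y_t+O(k^3\tau_t\eta_t^{-1/2})+\P(\sigma=t).
$$
We have $\sum_{t_1\le t<t_2}\tau_t=\log L+O(1/L)$. With Lemma \ref{lemGood}, this gives
$$
|\E e^{2ik\Theta_{t_2}}|\lesssim L^{-2/\beta}+k^3L^{-1/2}.
$$
The Erd\H{o}s-Tur\'an inequality, with frequencies up to $L^{1/10}$, completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemCon}]
Write $\eta,\tau$ for $\eta_t,\tau_t$. On $\mathcal D_t$ we have $\sum v_i^2|b_i|^4\lesssim Q/\eta^3$ and $\sum|b_i|^2\lesssim1/\eta$. Part (a) follows from $f''=2\sum v_ib_i^3$ and Cauchy-Schwarz.

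For (b), put $f_\gamma:=\sum\gamma_iv_ib_i$. Lemma \ref{lemBas}(c), the hypothesis on $s$, and \eqref{eqMZ} give, on $\mathcal D_t$,
\begin{equation}\label{eqW}
\|1/W+\z\|_p\lesssim y\eta^{-1/2},\qquad\|\Im(f_\gamma-f)\|_p+\eta\|f_\gamma'-f'\|_p\lesssim\sqrt{Q/\eta}.
\end{equation}

\emph{The terms $\vartheta$ and $a$.} We have $\sum\gamma_i\cdot\prod(x_j^+-z)=W(z)\prod(x_i-z)$. Its logarithmic derivative in $\nu$ is $f^+=f-f_\gamma'/W$. For $|z-z_t|\le\eta/8$ and $z':=z-\z$, the function $\Phi(z):=f^+(z')-f(z)$ is therefore equal to
$$
\big[f(z')-f(z)+\z f'(z')\big]+\z(f_\gamma'-f')(z')-f_\gamma'(z')\big(1/W(z')+\z\big).
$$
The first term is $O(\tau\sqrt Q/\eta)$ by (a). The second is centred, with $L^2$ norm $O(\sqrt{\tau Q}/\eta)$. The third has $L^2$ norm $O(\tau\eta^{-1/2}(|a|+\sqrt Q))$. As $\tau\le1/\eta$,
$$
|\E\Phi|\lesssim\tau\eta^{-1/2}(|a|+\sqrt Q),\qquad\E|\Phi|^2\lesssim\tau\eta^{-2}(|a|^2+Q).
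$$
By Cauchy's formula the same bounds hold for $\eta\Phi'(z_t)$. Since $\vartheta^+=\vartheta+\Im\Phi(z_t)$ and $a^+=(1-\tau)(a+\eta\Phi'(z_t))$,
\begin{align}
\E(\vartheta^+)^2&\le\vartheta^2+C\tau\eta^{-1/2}(\vartheta^2+|a|^2+Q),\label{eqC1}\\
\E|a^+|^2&\le(1-\tau)|a|^2+C\tau\eta^{-1/2}(|a|^2+Q).\label{eqC2}
\end{align}

\emph{The term $Q$.} Now evaluate $b_i,W,f_\gamma$ at $z':=z_{t+1}$, and put $\eta':=\Im z'$. Let
$$
G:=\operatorname{diag}(b_i),\quad V:=\operatorname{diag}(v_i),\quad\mathbf e:=(\sqrt{\gamma_i})_i,\quad\mathbf r:=G\mathbf e,\quad H:=GVG^*.
$$
Thus $H$ is diagonal with entries $h_i=v_i|b_i|^2$. Let $\mathbf u_j\perp\mathbf e$ be the unit eigenvectors of the compression that defines $x^+$. Then $v_j^+=\mathbf u_j^*V\mathbf u_j$, and by the Schur complement formula
$$
\sum_j\frac{\mathbf u_j\mathbf u_j^*}{x_j^+-z'}=TG,\qquad T:=I-\frac{\mathbf r\mathbf e^*}W.
$$
Hence $v_j^+/|x_j^+-z'|^2=\mathbf u_j^*THT^*\mathbf u_j$. The squares of these diagonal entries sum to at most $\Tr(THT^*)^2$, and so
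\begin{equation}\label{eqQ}
Q^+\le\eta'^3\Big(\sum h_i^2(1+2B_{ii})+\Tr(HB)^2\Big),
\end{equation}
where
$$
B:=T^*T-I=-\frac{\mathbf r\mathbf e^*}W-\frac{\mathbf e\mathbf r^*}{\overline W}+\frac{\Im(-1/W)}{\eta'}\,\mathbf e\mathbf e^*.
$$

By \eqref{eqW}, $1+2\E B_{ii}=1+2\tau+4\Re(\z b_i)+O(\tau\eta^{-1/2})$. On the other hand,
$$
h_i^2=\frac{v_i^2}{|x_i-z_t|^4}|1-\z b_i|^4=\frac{v_i^2}{|x_i-z_t|^4}\big(1-4\Re(\z b_i)+O(\tau/\eta)\big).
$$
The terms $\Re(\z b_i)$ cancel in the product. Since $\eta'^3=(1-\tau)^3\eta^3$, the sum in \eqref{eqQ} contributes $(1-\tau+O(\tau\eta^{-1/2}))Q$ in expectation.

Next, $\Tr(HB)^2$ is a quadratic expression in $A_0:=\mathbf e^*H\mathbf e$, $A_1:=\mathbf e^*H\mathbf r$, $\overline{A_1}$ and $\mathbf r^*H\mathbf r=\Im A_1/\eta'$. Expanding it gives
$$
|\Tr(HB)^2|\lesssim|W|^{-2}(A_0^2/\eta^2+|A_1|^2).
$$
Moreover $\eta'A_0=\Im f_\gamma$ and $A_0+2i\eta'A_1=f_\gamma'$. By (a), $|\Im f(z')|+\eta|f'(z')|\lesssim|\vartheta|+|a|+\sqrt Q/\eta$. Also $\|1/W\|_4^2\lesssim y$. So \eqref{eqW} gives $\eta^3\E|\Tr(HB)^2|\lesssim\tau(\vartheta^2+|a|^2+Q/\eta)$. We conclude that
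\begin{equation}\label{eqC3}
\E Q^+\le(1-\tau+C\tau\eta^{-1/2})Q+C\tau(\vartheta^2+|a|^2).
\end{equation}

Take $C\ge1$ and $C_1:=4C$. By \eqref{eqC2} and \eqref{eqC3}, $P:=Q+C_1|a|^2$ satisfies $\E P^+\le(1-\tau/2)P+C\tau\vartheta^2$, since $\eta\ge A$ is large. Finally $\eta'^{-1/4}\le(1+\tau/3)\eta^{-1/4}$. Adding \eqref{eqC1} proves (b).
\end{proof}

\section{Necessity of the condition}\label{secNec}

We show that if $N$ stays bounded, then smooth linear statistics fluctuate less than (B) requires. This uses a refinement of the local law. With $Z$ and $K$ as in Section \ref{secL}, put
$$
r(u):=\frac{m\Im\F_m(u)}{\Im u},\qquad\kappa^*(u):=\frac{\F_m'(u)\Im u}{\Im\F_m(u)}.
$$

\begin{lem}\label{lemRef}
If $K$ is large, then $\E Z(u)\lesssim\big(\min(r(u),|1-\kappa^*(u)|)+1/K\big)^{1/4}$.
\end{lem}

\begin{proof}
We use the notation of Proposition \ref{prMart}, with $p=2$. Theorem \ref{thLL} gives $\E Z1_{\mathcal G(u)^c}\lesssim1/K$. By \eqref{eqZ},
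$$
\E Z\lesssim\frac1K+\Big(\sum_{t<m}\omega_t\,(\E d_t1_{t<\sigma})^{1/2}\Big)^{1/2}.
$$
Since $\sum\omega_t\lesssim\min(1,r)$, it suffices to show that $\E d_t1_{t<\sigma}\lesssim|1-\kappa^*|+1/K$ when $|1-\kappa^*|\le1$.

Let $\kappa_t$ and $\kappa_t^*$ be the values of $\kappa$ for $F_t$ and for $\F_t$ at the deterministic point $z:=u+\ell\z_0$. Lemma \ref{lemBas}(b) gives $d_t\lesssim|1-\kappa_t|$ for $t<\sigma$. Differentiating \eqref{eqSemi} gives
$$
1-\kappa_t^*=\frac{1-\kappa^*}{1+\kappa^*\ell y/\eta}.
$$
As $\Re\kappa^*\ge0$, we get $|1-\kappa_t^*|\le|1-\kappa^*|$. Finally, $\kappa=s'\bar s\Im z/(s\Im s)$ and $|\kappa|\le1$, so
$$
|\kappa_t-\kappa_t^*|\lesssim\frac{|s_t(z)-S_t(z)|+\eta_t|s_t'(z)-S_t'(z)|}{\Im S_t(z)}.
$$
Since $S_t(z)=S_m(u)$, this has expectation $O(1/K)$ by Theorem \ref{thLL} and Cauchy's formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thMain}, (i)$\Rightarrow$(ii)]
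By an affine change of variables take $c_n=0$ and $\hat\rho_n=1$. Let $\Xi_n$ be the process on level $q_n$, and write $m$ for $n-q_n$. It suffices to prove that $N_n\to\infty$. Indeed, Theorem \ref{thRate} then gives convergence to $\Sine$ at the scale $\rho_n$ as well, and comparing intensities forces $\rho_n\to1$. Suppose instead that $N_n$ is bounded along a subsequence. We pass to further subsequences freely.

\emph{The limit of $\mu_m$.} Let $\varphi$ be smooth with compact support in $(-1,1)$, and put $\varphi_L:=\varphi(\cdot/L)$. The Helffer-Sj\"ostrand formula gives
\begin{equation}\label{eqHS}
\E|\Xi_n(\varphi_L)-\mu_m(\varphi_L)|\le C_\varphi\int_{[-1,1]\times(0,1]}\E Z(Lz)\,d^2z.
\end{equation}
By Theorem \ref{thLL}, the right side is bounded uniformly in $n$ and $L$. As $\Xi_n(\varphi_L)$ is tight, we may assume that $\mu_m$ converges vaguely to a measure $\mu$. Fatou's lemma gives $\mu(\varphi_L)=L\int\varphi+O_\varphi(1)$. Thus $\mu([-L,L])=O(L)$ for $L\ge1$, and $\mu(L\,\cdot)/L$ converges vaguely to Lebesgue measure. In particular $\Im S_m(i)$ is bounded below, and for each $z\in\HH$,
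\begin{equation}\label{eqK}
\lim_{L\to\infty}\liminf_n\ \Im(Lz)\Im S_m(Lz)=\infty.
\end{equation}

\emph{The limit of $\F_m$.} The functions
$$
\Gamma_n:=\frac{S_m-\Re S_m(i)}{\Im S_m(i)},\qquad\Upsilon_n:=\frac{\F_m-\Re\F_m(i)}{\Im\F_m(i)}
$$
map $\HH$ to itself and fix $i$. They differ by an automorphism of $\HH$ that fixes $i$. By compactness we may assume that $\Gamma_n\to\Gamma$ and $\Upsilon_n\to\Upsilon=\mathcal M\circ\Gamma$, where $\mathcal M$ is such an automorphism. We may also assume that $1/\Im S_m(i)\to\alpha\in[0,\infty)$ and $r_n:=m\Im\F_m(i)\to r_\infty\in[0,\infty]$.

The Nevanlinna representation of $\Gamma$ has measure $\alpha\mu$ and a linear term $a_0z$, with $a_0\ge0$ and $a_0+\alpha>0$. The properties of $\mu$ give, as $\eta\to\infty$,
$$
\Gamma'(i\eta)=a_0+o(1/\eta),\qquad\Im\Gamma(i\eta)=a_0\eta+\pi\alpha+o(1).
$$
If $\mathcal M$ is not the identity, then $|\mathcal M'(z)|\le C_{\mathcal M}(\Im z)^{-2}$. It follows that either $\Upsilon=\Gamma$ and $a_0>0$, or else $\Upsilon'(i\eta)=o(1/\eta)$. There are three cases.

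\emph{Case 1: $\Upsilon=\Gamma$ and $a_0>0$.} For each $z\in\HH$, $\lim_n\kappa^*(Lz)=\Upsilon'(Lz)\Im(Lz)/\Im\Upsilon(Lz)$, and this tends to $1$ as $L\to\infty$.

\emph{Case 2: $\Upsilon'(i\eta)=o(1/\eta)$ and $r_\infty<\infty$.} Now $\Upsilon$ has no linear term. Hence $\lim_nr(Lz)=r_\infty\Im\Upsilon(Lz)/\Im(Lz)$ tends to $0$ as $L\to\infty$.

In both of these cases, Lemma \ref{lemRef} and \eqref{eqK} give $\lim_L\limsup_n\E Z(Lz)=0$. By \eqref{eqHS}, Fatou's lemma and dominated convergence, $\E|\Sine(\varphi_L)-\mu(\varphi_L)|\to0$. This contradicts (B).

\emph{Case 3: $\Upsilon'(i\eta)=o(1/\eta)$ and $r_\infty=\infty$.} Differentiating \eqref{eqSub} gives
$$
1+m\F_m'(u)=\frac1{D(u)},\qquad D(u):=1-mF_0'(u+m\F_m(u)).
$$
By \eqref{eqSP}, $|1-D(u)|<1$, and so $\Re(m\F_m')\ge-1/2$. Dividing by $r_n$ shows that $\Re\Upsilon'\ge0$ on $\HH$. Harnack's inequality gives $\Re\Upsilon'(i)\le\eta\Re\Upsilon'(i\eta)\to0$. Hence $\Upsilon'$ is constant, and therefore zero. This means that $m\F_m'(i)=o(r_n)$, and so $r_n|D(i)|\to\infty$.

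Apply Lemma \ref{lemFix} to $\phi(\z):=F_0(i+m\z)$, which fixes $\F_m(i)$, with $\Psi(\z):=F_0(m\z)-\phi(\z)$. By \eqref{eqSP}, $\e\lesssim1/(r_n|D(i)|)\to0$. So $F_0(m\,\cdot)$ has a fixed point $\z_1$ with $|\z_1-\F_m(i)|=o(\Im\F_m(i))$ and $1-mF_0'(m\z_1)\sim D(i)$. Then $w=m\z_1$ solves \eqref{eqw}, and \eqref{eqN2} gives
$$
N_n\sim r_n\,|D(i)|\,\Im S_m(i)\to\infty.
$$
This contradicts the boundedness of $N_n$, and completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGZ} G. W. Anderson, A. Guionnet and O. Zeitouni, \emph{An Introduction to Random Matrices}, Cambridge University Press, 2010.
\bibitem{Ass} T. Assiotis, \emph{Uniqueness for DLR equations of $\mathrm{Sine}_\beta$}, arXiv:2609.06832.
\bibitem{BX} Z. Bao and R. Xu, \emph{Secular dynamics and the LFL for $\beta$ corner process}, arXiv:2611.15096.
\bibitem{Bar} Yu. Baryshnikov, \emph{GUEs and queues}, Probab. Theory Related Fields 119 (2001).
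\bibitem{BB} S. T. Belinschi and H. Bercovici, \emph{Atoms and regularity for measures in a partially defined free convolution semigroup}, Math. Z. 248 (2004).
\bibitem{Bou} P. Bourgade, \emph{Extreme gaps between eigenvalues of Wigner matrices}, J. Eur. Math. Soc. 24 (2022).
\bibitem{BEYY} P. Bourgade, L. Erd\H{o}s, H.-T. Yau and J. Yin, \emph{Fixed energy universality for generalized Wigner matrices}, Comm. Pure Appl. Math. 69 (2016).
\bibitem{BH} P. Bourgade and J. Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.
\bibitem{BMP} P. Bourgade, K. Mody and M. Pain, \emph{Optimal local law and central limit theorem for $\beta$-ensembles}, Comm. Math. Phys. 390 (2022).
\bibitem{CL} Z. Che and B. Landon, \emph{Local spectral statistics of the addition of random matrices}, arXiv:1701.00513.
\bibitem{CEH} G. Cipolloni, L. Erd\H{o}s and J. Henheik, \emph{Eigenstate thermalisation at the edge for Wigner matrices}, preprint (2023).
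\bibitem{CNV} T. Claeys, T. Neuschel and M. Venker, \emph{Boundaries of sine kernel universality for Gaussian perturbations of Hermitian matrices}, Random Matrices Theory Appl. 8 (2019).
\bibitem{Col} B. Collins, \emph{Product of random projections, Jacobi ensembles and universality problems arising from free probability}, Probab. Theory Related Fields 133 (2005).
\bibitem{Cue} C. Cuenca, \emph{Universal behavior of the corners of orbital beta processes}, Int. Math. Res. Not. (2021).
\bibitem{For} P. J. Forrester, \emph{Log-Gases and Random Matrices}, Princeton University Press, 2010.
\bibitem{GN} A. Galligo and J. Najnudel, \emph{Dynamics of roots of randomized derivative polynomials}, arXiv:2503.06650.
\bibitem{Gor} V. Gorin, \emph{Bulk universality for random lozenge tilings near straight boundaries and for tensor products}, Comm. Math. Phys. 354 (2017).
\bibitem{GH} V. Gorin and J. Huang, \emph{Dynamical loop equation}, Ann. Probab. 52 (2024).
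\bibitem{GP} V. Gorin and L. Petrov, \emph{Universality of local statistics for noncolliding random walks}, Ann. Probab. 47 (2019).
\bibitem{GS} V. Gorin and M. Shkolnikov, \emph{Multilevel Dyson Brownian motions via Jack polynomials}, Probab. Theory Related Fields 163 (2015).
\bibitem{Him} Z. Himwich, \emph{Rising GUE eigenvalue process from a fixed level}, arXiv:2604.27619.
\bibitem{HL} J. Huang and B. Landon, \emph{Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials}, Probab. Theory Related Fields 175 (2019).
\bibitem{HXX} J. Huang, S. Xu and Y. Xu, \emph{Dynamical edge universality and the Airy$_\beta$ line ensemble}, arXiv:2611.25364.
\bibitem{LSY} B. Landon, P. Sosoe and H.-T. Yau, \emph{Fixed energy universality of Dyson Brownian motion}, Adv. Math. 346 (2019).
\bibitem{Leb} T. Lebl\'e, \emph{CLT for fluctuations of linear statistics in the Sine-beta process}, Int. Math. Res. Not. (2021), arXiv:1809.03448.
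\bibitem{Met} A. P. Metcalfe, \emph{Universality properties of Gelfand-Tsetlin patterns}, Probab. Theory Related Fields 155 (2013), arXiv:1105.1272.
\bibitem{NV} J. Najnudel and B. Vir\'ag, \emph{The bead process for beta ensembles}, Probab. Theory Related Fields 179 (2021).
\bibitem{NS} A. Nica and R. Speicher, \emph{Lectures on the Combinatorics of Free Probability}, Cambridge University Press, 2006.
\bibitem{Pet} L. Petrov, \emph{Asymptotics of random lozenge tilings via Gelfand-Tsetlin schemes}, Probab. Theory Related Fields 160 (2014).
\bibitem{vSW} P. von Soosten and S. Warzel, \emph{Random characteristics for Wigner matrices}, Electron. Commun. Probab. 24 (2019).
\bibitem{VV} B. Valk\'o and B. Vir\'ag, \emph{Continuum limits of random matrices and the Brownian carousel}, Invent. Math. 177 (2009).

\end{thebibliography}

\end{document}
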